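# Near-Neighbor Lower Bounds without Obliviousness, and Tight Bounds for Dynamic Range Counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that dynamic approximate near-neighbor search in the $O(\log n)$-dimensional Hamming cube requires query time $\Omega((\log n/\log\log n)^2)$ when the update time is polylogarithmic. Larsen, Malkin, Weinstein and Yeo proved this bound for statistically oblivious data structures. For general data structures, no super-logarithmic bound was known in this dimension.

The same method gives an $\Omega((\log n/\log\log n)^2)$ bound for dynamic unweighted two-dimensional range counting, even modulo 2, and for dynamic range selection and range median. These bounds are tight. They improve the $\tilde\Omega(\log^{3/2}n)$ bounds of Larsen, Weinstein and Yu and settle Pătraşcu's range parity problem. All our bounds allow amortized updates and constant two-sided error.

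## 1. Introduction

We work in the cell-probe model, with cells and addresses of $w\ge\log n$ bits and a free read-only random string. Logarithms are base 2.

A data structure has *update time* $t_u\ge1$ if every sequence of at most $n$ updates makes at most $nt_u$ probes in expectation. It has *query time* $t_q$ if, after any such sequence, each query makes at most $t_q$ probes in expectation and is correct with probability at least $2/3$.

### 1.1 Previous results

**Near neighbors.** In dimension $d=\Theta(\log n)$, the best lower bounds for general dynamic data structures were inherited from the static problem [PTW10, WY14], and they do not exceed order $\log n$. Larsen, Malkin, Weinstein and Yeo [LMWY19] proved $\Omega(d\log n/(\log\log n)^2)$ for data structures whose memory access pattern is statistically almost independent of the operations. Their proof uses this obliviousness in two essential places.

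**Range counting.** Larsen [Lar12] proved $t_q=\Omega((\log n/\log(wt_u))^2)$ for planar range counting with $\Theta(\log n)$-bit *weights*. Weinstein and Yu [WY16] gave an amortized bound for that problem. For unweighted counting, range parity, range selection and range median, the best bound was $\tilde\Omega(\log^{3/2}n)$, by Larsen, Weinstein and Yu [LWY18]. These problems can be solved with $O((\log n/\log\log n)^2)$ query time and amortized update time [BGJS11, HMN11].

**Other Boolean problems.** Ko [Ko26a, Ko26b, Ko26c] recently proved $\Omega((\log n/\log\log n)^2)$ for multiphase Inner Product and Disjointness, and for problems that encode them. His argument uses a long random input attached to each query, about which the query's transcript reveals little. In our problems a query has only $O(\log n)$ bits, and its transcript can reveal all of them. The corresponding bound for range parity, a question going back to Pătraşcu [Pat07], is stated as open in [Ko26a].

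### 1.2 New results

**Theorem 1.** There is an absolute constant $\delta>0$ with the following property. Let $d\ge16\log n$ and $1\le c\le\delta\log n/\log(wt_u)$. Suppose a data structure supports insertions of points of $\{0,1\}^d$. A query must answer NEAR if some point is within Hamming distance $d/(4c)$, and FAR if no point is within distance $d/4$. Then
$$t_q=\Omega\!\left(\frac1c\left(\frac{\log n}{\log(wt_u)}\right)^2\right).$$

For $d=\Theta(\log n)$, this gives the bound of [LMWY19] with no obliviousness assumption. It holds for every constant approximation factor and already for the decision problem.

**Theorem 2.** Each of the following problems requires
$$t_q=\Omega\!\left(\left(\frac{\log n}{\log(wt_u)}\right)^2\right).$$

1. *Range parity*, and hence unweighted range counting: insert points of $[n]^2$, and report the parity of the number of points dominated by a query point.
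2. *Range selection* and *range median*: change entries of an array of length $n$, and report the entry of a given rank, or the median, in a query subarray.

Thus, for $w=\Theta(\log n)$, the optimal value of $\max(t_u,t_q)$ for each of these problems is $\Theta((\log n/\log\log n)^2)$.

For counting and parity, the whole trade-off is tight when $\log^{2+\Omega(1)}n\le t_u\le n$. Indeed, a $\Delta$-ary tree gives canonical intervals such that each prefix is a disjoint union of $O(\log_\Delta n)$ of them and each coordinate lies in $O(\Delta\log_\Delta n)$ of them. Keeping a counter for each product of two such intervals gives $t_q=O(\log_\Delta^2n)$ and $t_u=O(\Delta^2\log_\Delta^2n)$.

We do not claim that Theorem 1 is tight. Unlike the bound in [LMWY19], it also does not grow with $d$ when $d\gg\log n$.

### 1.3 The method

Following [Lar12], we combine the chronogram [FS89] with cell sampling [PTW10]. A decoder knows the memory before an epoch and a small sample of the cells overwritten since. The known obstacle is that the decoder cannot tell whether an unsampled cell was overwritten, so it cannot tell which simulated queries are valid. In [LWY18], validity is handled with Chebyshev polynomials, at a loss of $\sqrt{\log n}$. Two observations remove this loss.

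First, the chronogram only needs the cell sets charged to different epochs to be disjoint and to grow geometrically. We may therefore enlarge each set by a *container*, which is a somewhat larger set of addresses with a short description. We choose it so that every moderately sized set with a very short description contains few overwritten cells outside the container.

Second, this property makes inclusion–exclusion for validity converge geometrically. The addresses that simulations probe often form a set with a very short description, even if the simulations are invalid. So the overwritten cells among them, outside the container, can be listed. The other overwritten cells are probed rarely.

## 2. Conventions

All queries we analyze are Boolean. Run a constant number of independent copies, take the majority, and stop a query after $t=O(t_q)$ probes. This reduces the error to $10^{-6}$ and changes $w$ and $t_u$ by at most constant factors. Here $t_q\ge1/3$, since a query whose answer depends on the data must probe with probability at least $1/3$.

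We ask only one query, so its writes can be simulated locally. Once the random string is fixed, each query is a decision tree of depth at most $t$.

Let $b$ be the least power of two with $b\ge(wt_u)^4$, and put
$$\beta=b^{16},\qquad L=\frac{\log n}{\log\beta}.$$
We must show $t=\Omega(L^2/c)$ for Theorem 1 and $t=\Omega(L^2)$ for Theorem 2. We may assume that $L$, and hence $n$, exceeds any fixed constant. We may also assume $t\le\log^2n\le\sqrt b$. All $o(1)$ terms tend to zero with $n$, uniformly in the other parameters.

**Descriptions.** For finite objects $x,y$, let $\operatorname{cost}(x\mid y)$ be the prefix Kolmogorov complexity of $x$ given $y$. We use three standard facts:

- For fixed $y$, fewer than $2^{m+1}$ objects have cost at most $m$.
- Descriptions can be concatenated, and fixed algorithms applied to them, at constant overhead each.
- A list of $m$ words costs $O((m+1)w)$.

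**Hypercontractivity** [OD14, Chapter 9]. Norms are with respect to the uniform measure on the cube.

- **(H1)** Let $\mathcal Nf(y)=\mathbb E_{q\sim y}f(q)$, where $q\sim y$ flips each bit of $y$ independently with probability $\varepsilon\le1/2$. Then $\|\mathcal Nf\|_2\le\|f\|_{1+(1-2\varepsilon)^2}$. In particular, if $f$ is the indicator of a set of measure $\alpha$, then $\|\mathcal Nf\|_2^2\le\alpha^{1+\varepsilon}$.
- **(H2)** If $Z$ is a polynomial of degree at most $m$ in independent uniform signs and $\ell\ge2$, then $\|Z\|_\ell\le(\ell-1)^{m/2}\|Z\|_2$.

## 3. A chronogram with containers

Let $M$ be the memory at query time and let $M_1,\dots,M_k$ be earlier memory states. Put $C_i=\{a:M(a)\ne M_i(a)\}$. Let $\Gamma_i$ be finite side information that includes $M_i$, the query trees, and all numerical parameters.

**Lemma 3.** Suppose $s_1\ge\beta$, $s_{i+1}=\beta^4s_i$, and $|C_i|\le s_i$ for all $i$. Let $H_1$ be any set of at most $s_1/\beta$ addresses. There are address sets $H_1\subseteq\dots\subseteq H_k$ and $A_1,\dots,A_k$ such that, with
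$$W_i=(A_i\cup C_i)\setminus H_i,\qquad D_i=C_i\setminus(A_i\cup H_i),\qquad \Gamma_i^+=(\Gamma_i,H_i,M|_{H_i}),$$
the following hold.

1. The sets $W_i$ are pairwise disjoint, $|W_i|\le2s_i\beta^{5/2}$, and $|H_i|\le s_i/\beta$.
2. $\operatorname{cost}(A_i\mid\Gamma_i^+)=O(s_i/\sqrt\beta)$.
3. If $|R|\le s_i\beta^2$ and $\operatorname{cost}(R\mid\Gamma_i^+)\le s_i/\beta$, then $|R\cap D_i|\le s_i/\sqrt\beta$.

*Proof.* Given $H_i$, start with $A_i=\varnothing$. While some set $R$ violates (3), add it to $A_i$. Each step removes more than $s_i/\sqrt\beta$ elements from $D_i$, so there are at most $\sqrt\beta$ steps. Hence $|A_i|\le s_i\beta^{5/2}$, and concatenating the descriptions of the added sets gives (2).

Put $H_{i+1}=H_i\cup W_i$. This makes the $W_i$ disjoint, and $|H_{i+1}|\le s_i/\beta+2s_i\beta^{5/2}\le s_{i+1}/\beta$. ∎

We call $A_i$ the *container* and $D_i$ the set of *hidden* cells. When working at one scale, we drop the index $i$.

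Call an object **simple** if its cost given $\Gamma$ is at most $bs/\sqrt\beta$. The family of simple objects depends only on $\Gamma$. Since $b\ge w^4$, Lemma 3 gives:

> **(S)** Any object computed by a fixed algorithm from $\Gamma^+$, $A$, and $O(ws/\sqrt\beta)$ further words is simple.

Let $P(q)$ be the set of addresses in $W$ that query $q$ probes on the true memory $M$. For $T\subseteq W$, the *$T$-simulation* runs $q$ on the old memory $M_i$, overwritten with the true contents on $H\cup T$. Let $S_T(q)$ be the set of addresses outside $H\cup T$ that it probes. The simulation is determined by $\Gamma^+$, $T$ and $M|_T$.

**Lemma 4.** We have $P(q)\subseteq T$ if and only if $S_T(q)$ avoids both $A$ and $D$. In that case the simulation equals the true execution.

*Proof.* The two memories agree outside $W\setminus T$. So the executions agree up to and including the address of the first probe to $W\setminus T$. Either both make such a probe or neither does. Finally, $W=(A\setminus H)\cup D$. ∎

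The decoder can test whether a simulation avoids $A$. The remaining task is to deal with $D$.

## 4. Near neighbors: proof of Theorem 1

We will construct a simple subset of the cube that contains most of the cube but few recently inserted points. For random points, no such set exists.

### 4.1 The instance

Set
$$\varepsilon=\frac1{4\cdot10^6\lceil c\rceil},\qquad k=\lfloor L/12\rfloor,\qquad r=\lfloor\varepsilon L/250\rfloor,$$
$$n_i=\lceil\sqrt n\rceil\beta^{4i},\qquad s_i=bn_i.$$
For small enough $\delta$ we have $r\ge1$. Also $n_k\le n/2$. Suppose, for a contradiction, that $t\le kr/2000$.

Draw $n$ independent uniform points and an independent uniform integer $\tau\in(n/2,n]$. Insert the first $\tau$ points. Let $X_i$ be the multiset of the last $n_i$ inserted points, and let $M_i$ be the memory just before their insertion. Let $\Gamma_i$ consist of $M_i$, $\tau$, the query trees and the parameters. Then $X_i$ is independent of $\Gamma_i$.

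Let $\mathrm{far}(q)$ indicate that the data structure answers FAR. Unless another distribution is specified, expectations over $q$ or $y$ are uniform on the cube. With positive probability, all of the following hold.

- **(E1)** $|C_i|\le s_i$ for all $i$.
- **(E2)** $\mathbb E_q\,\mathrm{far}(q)\ge0.999$ and $\frac1k\sum_i\mathbb E_{x\in X_i}\mathcal N\mathrm{far}(x)\le0.001$.
- **(E3)** For every $i$ and every $Y\subseteq\{0,1\}^d$ that is simple at scale $i$, the fraction of $X_i$ in $Y$ is within $0.01$ of the measure of $Y$.

For (E1), each insertion is among the last $n_i$ with probability at most $2n_i/n$ over $\tau$. So $\mathbb E|C_i|\le2n_it_u$, and (E1) fails with probability at most $2kt_u/b=o(1)$.

For (E2), a uniform query has a point within distance $d/4$ with probability at most $ne^{-d/8}\le10^{-6}$. A query $q\sim x$ is farther than $d/(4c)$ from $x$ with probability at most $4c\varepsilon\le10^{-6}$. Adding the error probability and applying Markov's inequality, (E2) fails with probability at most $0.004$.

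For (E3), condition on $\Gamma_i$. There are fewer than $2^{n_i/b^6+1}$ simple sets. By Hoeffding's inequality, each fails with probability at most $2\exp(-2\cdot10^{-4}n_i)$. The total failure probability is $o(1)$.

Fix an outcome satisfying (E1)–(E3). Let $H_1$ be the set of addresses probed on $M$ by more than an $n^{-1/4}$ fraction of queries. Then $|H_1|\le tn^{1/4}\le s_1/\beta$. Apply Lemma 3.

Since the $W_i$ are disjoint, at least half the scales have $\mathbb E_q|P(q)|\le2t/k\le r/1000$. By (E2), at least nine tenths of the scales have $\mathbb E_{x\in X_i}\mathcal N\mathrm{far}(x)\le0.01$. Fix a scale with both properties and drop its index. The function $f(q)=\mathrm{far}(q)\,\mathbf 1[|P(q)|\le r]$ satisfies
$$\mathbb E_qf(q)\ge0.998,\qquad \mathbb E_{x\in X}\mathcal Nf(x)\le0.01.\tag{1}$$

We use the following consequence of (H1) twice. Let $S(q)$ be sets of at most $t$ addresses. Let $B$ be a set of addresses, each lying in $S(q)$ for at most an $n^{-1/4}$ fraction of queries. Then
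$$\mathbb E_y\sum_{a\in B}\Pr_{q\sim y}[a\in S(q)]^2\le\sum_{a\in B}\Pr_q[a\in S(q)]^{1+\varepsilon}\le tn^{-\varepsilon/4}\le\beta^{-61r}.\tag{2}$$

### 4.2 Sampling

This step follows the static approach of [PTW10]. Put $p=\beta^{-4}$. Include each address of $W$ in $T$ independently with probability $p$, and define
$$V(q)=f(q)\,p^{-|P(q)|}\,\mathbf 1[P(q)\subseteq T].$$
Then $\mathbb E_TV=f$. The covariance of $V(q)$ and $V(q')$ is zero if $P(q)\cap P(q')=\varnothing$, and is at most $\beta^{8r}$ otherwise. Since $W$ avoids $H_1$, (2) applies to the sets $P(q)$ with $B=W$ and gives
$$\mathbb E_T\mathbb E_y(\mathcal NV(y)-\mathcal Nf(y))^2\le\beta^{8r-61r}\le1/\beta.$$

By three applications of Markov's inequality, we can fix $T$ such that
$$|T|\le8s\beta^{-3/2},\qquad \mathbb E_{x\in X}\mathcal NV(x)\le0.04,\qquad \|\mathcal NV-\mathcal Nf\|_2^2\le4/\beta.$$
By (1), $\mathcal Nf\ge0.9$ on at least a $0.98$ fraction of the cube. Therefore
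$$\Pr_y[\mathcal NV(y)\ge0.8]\ge0.98-o(1),\qquad \Pr_{x\in X}[\mathcal NV(x)>0.2]\le0.2.\tag{3}$$

Write $S=S_T$. By Lemma 4,
$$V(q)=g(q)\,\mathbf 1[S(q)\cap D=\varnothing].$$
Here $g(q)=p^{-j}$ if the simulation answers FAR, probes exactly $j\le r$ cells of $T$, and has $S(q)\cap A=\varnothing$. Otherwise $g(q)=0$. So $0\le g\le\beta^{4r}$, and $g$ is computable from $\Gamma^+,A,T,M|_T$.

It remains to approximate $\mathcal NV$ by a simple function, both on most of the cube and on most of $X$.

### 4.3 Removing the hidden cells

Let $a$ be an address or $\infty$. Let $I_B(q,a)$ indicate that $S(q)$ has no element of $B$ smaller than $a$. For every $E\subseteq D$,
$$I_D(q,a)=I_E(q,a)\Bigg(1-\sum_{\substack{a'\in S(q)\cap(D\setminus E)\\a'<a}}I_D(q,a')\Bigg).\tag{4}$$
If $I_E(q,a)=0$, both sides vanish. Otherwise the sum is 1 if $S(q)\cap D$ has an element below $a$, because exactly the least such element contributes, and it is 0 if not.

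We iterate (4) $h=5r$ times, replacing the sum by a sample each time. We construct weights $u_j(q,a)\ge0$ and functions $U_j(q)\ge0$ that control their size. Start with $u_0(q,\infty)=g(q)$, all other $u_0(q,a)=0$, and $U_0=1$. At stage $j$, define
$$R_j=\Big\{a:\ \mathbb E_q\big[U_j(q)\mathbf 1[a\in S(q)]\big]>\frac{\mathbb E_qU_j(q)}{\beta s}\Big\},\qquad E_j=D\cap(R_0\cup R_j),$$
$$V_j(q)=\sum_au_j(q,a)I_D(q,a),\qquad F_j(q)=\sum_au_j(q,a)I_{E_j}(q,a).$$
Thus $V_0=V$. Given a set $T_{j+1}\subseteq D\setminus E_j$, chosen below, put
$$u_{j+1}(q,a')=p^{-1}\mathbf 1[a'\in S(q)\cap T_{j+1}]\sum_{a>a'}u_j(q,a)I_{E_j}(q,a),$$
$$U_{j+1}(q)=p^{-1}|S(q)\cap T_{j+1}|\,U_j(q).$$
By induction,
$$0\le V_j(q)\le\sum_au_j(q,a)\le\beta^{4r}U_j(q)\le\beta^{4r+5j}.\tag{5}$$

Call $y$ *good* if $\sum_{a\notin R_0}\Pr_{q\sim y}[a\in S(q)]^2\le\beta^{-60r}$. Since $1/(\beta s)\le n^{-1/4}$, (2) shows that all but a $1/\beta$ fraction of the cube is good. Let $\lambda$ be the equal mixture of the uniform distributions on the cube and on $X$.

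**Choosing $T_{j+1}$ for $j<h$.** Sample each element of $D\setminus E_j$ independently with probability $p$. None of these elements is in $R_j$, and $|D|\le s$. Hence
$$\mathbb E_{T_{j+1}}\mathbb E_qU_{j+1}\le\beta^{-1}\,\mathbb E_qU_j.$$

By (4), the error $e_j=V_j+V_{j+1}-F_j$ has mean zero at every $q$. We can write
$$\mathcal NV_{j+1}(y)=p^{-1}\sum_{a\in T_{j+1}}z_a(y),$$
where $z_a$ does not depend on $T_{j+1}$. By (5), $0\le z_a(y)\le\beta^{4r+5j}\Pr_{q\sim y}[a\in S(q)]$. The set $D\setminus E_j$ avoids $R_0$, so for good $y$,
$$\mathbb E_{T_{j+1}}(\mathcal Ne_j(y))^2\le p^{-1}\sum_{a\in D\setminus E_j}z_a(y)^2\le\beta^{4+8r+10j-60r}\le\beta^{-2}.$$
By Markov's inequality, we can fix $T_{j+1}$ with
$$|T_{j+1}|\le4ps,\qquad \mathbb E_qU_{j+1}\le\frac4\beta\,\mathbb E_qU_j,\qquad \mathbb E_{y\sim\lambda}\big[\mathbf 1[y\text{ good}](\mathcal Ne_j(y))^2\big]\le\frac4{\beta^2}.\tag{6}$$

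**The approximation is simple.** The function $U_j$, and hence $R_j$, is computable from $\Gamma^+,T,M|_T,T_1,\dots,T_j$. The lists $E_0,E_1,\dots$ are not needed for this computation, which keeps the descriptions from growing geometrically. Thus
$$\operatorname{cost}(R_j\mid\Gamma^+)=O\big(w(s\beta^{-3/2}+hps)\big)\le s/\beta.$$
Also $|R_j|\le t\beta s\le s\beta^2$. Lemma 3(3) gives $|E_j|\le2s/\sqrt\beta$. Since $h=O(w)$, all the sets $T_j$ and $E_j$ together occupy $O(ws/\sqrt\beta)$ words. By (S), both
$$\psi=\sum_{j<h}(-1)^j\mathcal NF_j\qquad\text{and}\qquad Y=\{y:\psi(y)\ge1/2\}$$
are simple.

**The approximation is accurate.** Telescoping gives $V=\sum_{j<h}(-1)^j(F_j+e_j)+(-1)^hV_h$. So by (5),
$$|\mathcal NV-\psi|\le\beta^{4r}\mathcal NU_h+\sum_{j<h}|\mathcal Ne_j|.\tag{7}$$

The first term on the right has mean at most $\beta^{4r}(4/\beta)^{5r}=o(1)$ on the cube. Let $Y_0$ be the set of points that are not good or at which this term exceeds $0.05$. It has measure $o(1)$ and is simple by (S). By (E3), it contains at most a $0.01+o(1)$ fraction of $X$.

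By (6), the good points at which the last sum in (7) exceeds $0.05$ have $\lambda$-measure at most $40h/\beta=o(1)$.

Hence $|\mathcal NV-\psi|\le0.1$ except on an $o(1)$ fraction of the cube and a $0.01+o(1)$ fraction of $X$. By (3), the simple set $Y$ has measure at least $0.98-o(1)$ and contains at most a $0.21+o(1)$ fraction of $X$. This contradicts (E3).

Therefore $t>kr/2000=\Omega(L^2/c)$, which proves Theorem 1. ∎

**Remark.** The model of [LMWY19] also allows free client memory. The proof tolerates $n^{1-\gamma}$ such bits for any constant $\gamma\in(0,1)$. Add them to $H_1$, replace $\sqrt n$ by $n^{1-\gamma/2}$ in $n_i$, and take $k=\lfloor\gamma L/12\rfloor$. Probes to $H_1$ are never charged.

## 5. Simulating a batch of queries

For range counting we simulate many queries at once, as in [PT06, Pat11]. This section applies to any Boolean problem.

We first prove a version of inclusion–exclusion that leaves frequently occurring elements unexpanded. The construction combines the fingerprint idea of Kleitman and Winston [KW82] with multiplicative updates in the style of Winnow [Lit88].

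**Lemma 5.** Let $S$ be a random subset of a finite ordered set, with $|S|\le\ell$ always. Let $0<\theta<1$ and $0<\eta\le1/2$. There is a map $J\mapsto R(J)$ on subsets, computed by a fixed algorithm from $\theta$, $\eta$ and the law of $S$, with the following properties. Call $J$ *admissible* if $J\cap R(J)=\varnothing$.

(a) For every set $D$,
$$\mathbf 1[S\cap D=\varnothing]=\sum_{\substack{J\subseteq D\\\text{admissible}}}(-1)^{|J|}\,\mathbf 1[J\subseteq S]\,\mathbf 1[S\cap D\cap R(J)=\varnothing].$$

(b) For every admissible $J$,
$$\Pr[J\subseteq S]\le(2\theta)^{|J|}\exp\big(2\eta\ell-\eta\theta|R(J)|\big).$$

*Proof.* Given $J$, assign weight $\omega=1$ to every outcome of $S$. Scan the elements $a$ of the ground set in increasing order.

- If $\mathbb E[\omega\,\mathbf 1[a\in S]]>\theta\,\mathbb E\omega$, put $a$ in $R(J)$ and multiply $\omega$ by $1-\eta$ on outcomes containing $a$.
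- Otherwise, if $a\in J$, multiply $\omega$ by $1/\theta$ on outcomes containing $a$.

A step of the first kind multiplies $\mathbb E\omega$ by at most $1-\eta\theta$. A step of the second kind at most doubles it. So at the end, $\mathbb E\omega\le2^{|J|}e^{-\eta\theta|R(J)|}$. If $J$ is admissible, every outcome containing $J$ has final weight at least $\theta^{-|J|}(1-\eta)^\ell\ge\theta^{-|J|}e^{-2\eta\ell}$. This proves (b).

For (a), note that whether $a\in R(J)$ depends only on the elements of $J$ smaller than $a$. We use induction on $|D|$; the empty case is clear. Let $a=\max D$. Every admissible subset of $D$ is $J$ or $J\cup\{a\}$ for an admissible $J\subseteq D\setminus\{a\}$. Fix such a $J$.

If $a\in R(J)$, then $J\cup\{a\}$ is inadmissible, and the term of $J$ acquires the factor $\mathbf 1[a\notin S]$.

If $a\notin R(J)$, then $J\cup\{a\}$ is admissible and $R(J\cup\{a\})\cap D=R(J)\cap D$. The two terms sum to the old term times $1-\mathbf 1[a\in S]$.

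So adding $a$ multiplies the whole sum by $\mathbf 1[a\notin S]$, as required. ∎

Now fix a scale in Lemma 3. Let $Q$ be a finite set of queries, specified by $\Gamma$. Let $\mathrm{out}(q)\in\{\pm1\}$ be the output on the true memory.

**Proposition 6.** Suppose $K=s/(\beta b^2)$ is a positive integer, and let $1\le r\le w$ be an integer. Put $\varphi(q)=\mathrm{out}(q)\,\mathbf 1[|P(q)|\le r]$. Then, for $\mathbf q=(q_1,\dots,q_K)\in Q^K$,
$$\prod_{j=1}^K\varphi(q_j)=\sum_\nu g_\nu(\mathbf q)+\mathrm{Rem}(\mathbf q),$$
where the sum has at most $\beta^{10rK}$ terms, each $g_\nu:Q^K\to\{-1,0,1\}$ is simple, and $\mathbb E|\mathrm{Rem}|\le100^{-K}$ for uniform $\mathbf q$.

*Proof.* Put $u=rK$. The number of sets $T\subseteq W$ with $|T|\le u$ is at most $(2es\beta^{5/2}/u)^u\le\beta^{4u}$.

For such a $T$, let $S_T(\mathbf q)=\bigcup_jS_T(q_j)$. Define $g_T(\mathbf q)$ to be the product of the $K$ simulated outputs if the following conditions hold, and 0 otherwise:

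- each simulation probes at most $r$ cells of $T$;
- together they probe every cell of $T$;
- $S_T(\mathbf q)\cap A=\varnothing$.

By Lemma 4, $g_T\cdot\mathbf 1[S_T\cap D=\varnothing]$ equals $\prod_j\varphi(q_j)$ when $\bigcup_jP(q_j)=T$, and is zero otherwise. Hence
$$\prod_j\varphi(q_j)=\sum_{T\subseteq W,\ |T|\le u}g_T(\mathbf q)\,\mathbf 1[S_T(\mathbf q)\cap D=\varnothing].\tag{8}$$

For each $T$, expand the indicator by Lemma 5. We apply the lemma to $S_T(\mathbf q)$ for uniform $\mathbf q$, with
$$\ell=tK,\qquad \eta=\frac1{2t},\qquad \theta=\frac u{2\beta s}.$$
Keep the terms with $|J|\le5u$ and $|R(J)|\le s\beta^2$, and put the others into $\mathrm{Rem}$.

*The kept terms.* For each $T$, there are at most $(es/(5u))^{5u}\le(\beta b^2)^{5u}\le\beta^{6u}$ of them. This gives at most $\beta^{10u}$ terms in total.

The set $R(J)$ is computable from $\Gamma^+,T,M|_T,J$, so
$$\operatorname{cost}(R(J)\mid\Gamma^+)=O(uw)\le Kb^2=s/\beta.$$
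By Lemma 3(3), $|D\cap R(J)|\le s/\sqrt\beta$. A kept term is computable from $\Gamma^+,A,T,M|_T,J$ and the list $D\cap R(J)$. It is therefore simple by (S).

*The remainder.* We use Lemma 5(b), the bound $e^{2\eta\ell}=e^K\le e^u$, and the inequality $\sum_{J\subseteq D}z^{|J|}\le e^{zs}$ for $z\ge0$. For fixed $T$, the terms with $|J|>5u$ have total $L^1$ norm at most
$$e^u\beta^{-5u}\sum_{J\subseteq D}(2\beta\theta)^{|J|}\le e^{2u}\beta^{-5u}.$$
The terms with $|R(J)|>s\beta^2$ have total $L^1$ norm at most
$$e^u\,e^{2\theta s}\,e^{-u\beta/(4t)}\le e^{2u}\beta^{-5u}.$$
Summing over $T$ gives $\mathbb E|\mathrm{Rem}|\le2(e^2/\beta)^u\le100^{-K}$. ∎

## 6. Range counting and selection: proof of Theorem 2

In this section, set
$$k=\lfloor L/32\rfloor,\qquad r=\lfloor k/80\rfloor\ge1,\qquad G=\beta^{8k}\le n^{1/4},\qquad Q=\{0,\dots,G-1\}^2.$$

### 6.1 Butterflies as rectangles

We use Pătraşcu's correspondence between butterfly graphs and rectangles [Pat11], also used in [LWY18]. Fix a depth $1\le h\le8k$ and put $N=\beta^h$.

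- For $0\le j\le h$, a *level-$j$ node* is a part of the partition of $Q$ into $\beta^j$ equal columns and $\beta^{h-j}$ equal rows.
- For $1\le j\le h$, a *level-$j$ edge* is a part of the partition into $\beta^j$ equal columns and $\beta^{h+1-j}$ equal rows. It joins the nodes of levels $j-1$ and $j$ that contain it.

There are $N$ nodes per level and $h\beta^{h+1}$ edges in total. The nodes and edges containing a point $q$ form a path of $h$ edges. For uniform $q$, this path is uniform among $N^2$ possibilities, and its node at each level is uniform. Given signs $X$ on the edges, let $\chi_X(q)$ be their product along the path of $q$.

Put $K=N/b$. Call $\mathbf q\in Q^K$ *spread* if at least $7K/8$ of its paths are *isolated*, meaning that they share no node with any other path of the batch.

**Lemma 7.**

(a) A uniform batch fails to be spread with probability at most $100^{-K}$.

(b) Fix $g:Q^K\to[-1,1]$ and let
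$$Z(X)=\mathbb E_{\mathbf q}\Big[g(\mathbf q)\,\mathbf 1[\mathbf q\text{ spread}]\prod_j\chi_X(q_j)\Big].$$
For uniform signs $X$,
$$\Pr\big[|Z(X)|>4^K\beta^{-hK/16}\big]\le2^{-K\beta^{3/4}}.$$

*Proof.* (a) If the batch is not spread, then at least $K/16$ paths meet an earlier path, or at least $K/16$ meet a later one. Given the earlier paths, a path meets one of them with probability at most $(h+1)K/N=(h+1)/b=o(1)$. By symmetry, the failure probability is at most $2\cdot2^K((h+1)/b)^{K/16}\le100^{-K}$.

(b) For an edge set $O$, let $\pi_O$ be the probability that the batch is spread and that $O$ is exactly the set of edges it uses an odd number of times. Then $Z$ is a polynomial of degree at most $hK$. Its coefficient at $\prod_{e\in O}X_e$ has absolute value at most $\pi_O$.

Every isolated path is a connected component of $O$ with $h$ edges. Since $|O|\le hK$, there are at most $K$ such components. Choosing the positions of $7K/8$ isolated paths gives
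$$\pi_O\le2^K(K/N^2)^{7K/8}\le2^K\beta^{-7hK/8}.$$
Since $\sum_O\pi_O\le1$, Parseval's identity gives $\|Z\|_2\le2^{K/2}\beta^{-7hK/16}$. By (H2) with $\ell=\beta^{3/4}$,
$$\|Z\|_\ell\le\beta^{3hK/8}\|Z\|_2\le2^K\beta^{-hK/16}.$$
Markov's inequality applied to $|Z|^\ell$ finishes the proof. ∎

### 6.2 The reductions

For $i=1,\dots,k$, take the butterfly of depth $h_i=4(k+i)$. It has $m_i=h_i\beta^{h_i+1}$ edges. In total this gives $m=\sum_im_i\le n^{1/3}$ rectangles, all initially inactive.

Consider the following intermediate problem. An update toggles a rectangle between active and inactive. A query $q\in Q$ asks for the parity of $z(q)$, the number of active rectangles containing $q$.

We reduce it to each problem in Theorem 2. Each reduction uses at most $n/2$ setup updates, four updates per toggle, and one query per query. The reductions follow ideas from [Pat11, JL11, LWY18].

For a rectangle $[x_1,x_2)\times[y_1,y_2)$, call the corners $(x_1,y_1)$ and $(x_2,y_2)$ positive, and the other two negative. Its indicator at $q$ equals the number of positive corners dominated by $q$ minus the number of negative corners dominated by $q$.

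**Range parity.** A toggle inserts the four corners. To keep all inserted points distinct, expand each point of $\{0,\dots,G\}^2$ into a $\lceil\sqrt n\rceil\times\lceil\sqrt n\rceil$ block of $[n]^2$. Insert a fresh point of the corner's block, and query at the upper right point of the block of $q$.

**Range selection.** The values are pairs in lexicographic order, together with $\pm\infty$. The array begins with the fixed entries $(y,j)$ for $0\le y<G$ and $1\le j\le m+1$. Then comes one slot for each corner of each rectangle, sorted by $x$-coordinate.

The slot of a corner $(x',y')$ holds $(y',0)$ when the corner is *on*, and $+\infty$ otherwise. Positive corners are on when their rectangle is active, and negative corners are on when it is inactive.

A point $q=(x,y)$ then dominates exactly $z(q)+z_0(q)$ corners that are on, where $z_0(q)$ is the fixed number of negative corners it dominates. Consider the prefix consisting of the fixed entries and all slots with $x'\le x$. Exactly $y(m+1)+z_0(q)+z(q)$ of its entries are smaller than $(y,1)$. Its entry of rank $(y+1)(m+1)+z_0(q)$ is therefore $(y,m+1-z(q))$, which reveals $z(q)$.

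**Range median.** Let $\ell=O(Gm)=o(n)$ be the length of this array. Prepend $2\ell$ copies of $-\infty$ followed by $\ell$ copies of $+\infty$. By moving the left endpoint of the range, the number of added $+\infty$ entries minus the number of added $-\infty$ entries can be made any integer in $[-\ell,\ell]$. To select rank $j$ in a prefix of length $\ell'$, make this difference $2j-1-\ell'$ and ask for the median.

### 6.3 The lower bound

Perform $\rho=\lfloor n/(8k)\rfloor$ rounds. In round $v$, for each $i$, toggle edge number $v\bmod m_i$ of butterfly $i$ with probability $1/2$, independently. Including setup, this uses at most $n$ updates. Query after an independent uniform round $\tau\in(\rho/2,\rho]$.

Let $M_i$ be the memory after round $\tau-m_i$, and put $s_i=b\beta^{h_i+1}$. Then $s_{i+1}=\beta^4s_i$. The batch sizes in Proposition 6 and Lemma 7 agree:
$$K_i=s_i/(\beta b^2)=\beta^{h_i}/b.$$

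Let $X^i$ give sign $-1$ to the edges of butterfly $i$ that are active at query time, and $+1$ to the others. The correct answer, as a sign, is $F(q)=\prod_i\chi_{X^i}(q)$.

Let $\Gamma_i$ consist of $M_i$, $\tau$, the query trees, the parameters, and all toggle coins except those of butterfly $i$ in rounds $\tau-m_i+1,\dots,\tau$. Each edge of butterfly $i$ has exactly one omitted coin. So, given $\Gamma_i$, the signs $X^i$ are uniform and every $X^j$ with $j\ne i$ is fixed.

With positive probability, all of the following hold.

- **(F1)** $|C_i|\le s_i$ for all $i$.
- **(F2)** At most a $10^{-4}$ fraction of $Q$ is answered incorrectly.
- **(F3)** For every $i$ and every $g:Q^{K_i}\to\{-1,0,1\}$ that is simple at scale $i$,
$$\Big|\mathbb E_{\mathbf q}\Big[g(\mathbf q)\,\mathbf 1[\mathbf q\text{ spread}]\prod_jF(q_j)\Big]\Big|\le4^{K_i}\beta^{-h_iK_i/16},$$
where "spread" refers to butterfly $i$.

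For (F1), averaging over $\tau$ gives $\mathbb E|C_i|\le(2m_i/\rho)nt_u=O(k^2t_us_i/b)$. The failure probability is $O(k^3t_u/b)=o(1)$.

Condition (F2) fails with probability at most $0.01$, by Markov's inequality.

For (F3), condition on $\Gamma_i$ and absorb the fixed factors $\chi_{X^j}$, $j\ne i$, into $g$. Since $bs_i/\sqrt\beta=K_i\beta^{11/16}$, there are fewer than $2^{K_i\beta^{11/16}+1}$ simple functions. By Lemma 7(b), each fails with probability at most $2^{-K_i\beta^{3/4}}$. The total failure probability over all scales is $o(1)$.

Fix an outcome satisfying (F1)–(F3), and apply Lemma 3 with $H_1=\varnothing$. Suppose $t\le kr/10$. Since the $W_i$ are disjoint, some scale $i$ has $\mathbb E_q|P(q)|\le r/10$.

At this scale, write $K=K_i$ and let $\varphi$ be as in Proposition 6. By (F2) and Markov's inequality, $\mathbb E_q[\varphi(q)F(q)]\ge1/2$. The queries of a batch are independent, so
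$$2^{-K}\le\mathbb E_{\mathbf q}\prod_j\varphi(q_j)F(q_j).$$

Discard the batches that are not spread, using Lemma 7(a). On the remaining batches, expand by Proposition 6 and bound each term by (F3). This gives
$$2^{-K}\le100^{-K}+100^{-K}+\beta^{10rK}\,4^K\beta^{-h_iK/16}.$$
Since $h_i/16\ge k/4\ge20r$, the last term is at most $(4/\beta^{10})^K\le100^{-K}$. Thus $2^{-K}\le3\cdot100^{-K}$, a contradiction.

Hence $t>kr/10=\Omega(L^2)$, which proves Theorem 2. ∎
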